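\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\def\g{{\mathfrak g}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\cR{{\mathcal R}}
\def\cO{{\mathcal O}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\Ad{\operatorname{Ad}}
\def\ad{\operatorname{ad}}
\def\Bx{\operatorname{Box}}
\def\eps{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{defin}[thm]{Definition}

\begin{document}
\title{Norm rigidity and super-approximation for thin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated subgroup of $\GL_d(\Z[1/q_0])$ whose Zariski closure has perfect identity component. We show that the Cayley graphs of $\Gamma$ modulo $q$ are expanders as $q$ runs over \emph{all} integers prime to $q_0$. This is the super-approximation conjecture of Salehi Golsefidy and Varj\'u. When the closure is semisimple we also show that, barring an obvious obstruction, every element of the ring spanned by $\Gamma$ is a sum of boundedly many elements of $\pm\Gamma$. It follows that a norm on $\Z^d$ invariant under a Zariski dense subgroup of $\SL_d(\Z)$ is discrete or has profinite completion. This answers two questions of Polterovich, Shalom and Shem-Tov. Both theorems come from one sum--product theorem in characteristic zero.
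\end{abstract}

\section{Introduction}
Hilbert's solution of Waring's problem says that the $k$-th powers, sparse as they are, add up to every natural number in a bounded number of steps. Selberg's $3/16$ theorem implies that the congruence quotients of $\SL_2(\Z)$ are expanders. We prove analogues of both results for \emph{thin} groups, that is, groups of matrices which may have infinite index in the integer points of their Zariski closure. The two analogues have a common source, to which we were led by a problem on invariant norms posed by Polterovich, Shalom and Shem-Tov \cite{PSS}. We begin with that problem.

\paragraph{Invariant norms and two constructions.}
Let $\Gamma<\GL_d(\Z)$. A \emph{$\Gamma$-invariant norm} on the group $\Z^d$ is a symmetric subadditive function $\norm\cdot:\Z^d\to[0,\infty)$ which vanishes exactly at $0$ and is constant on $\Gamma$-orbits. There are two evident sources of non-discrete examples.

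\begin{con}[Congruence norms]
Given integers $1=m_0<m_1<\cdots$, each dividing the next, put $\norm v=\inf\{2^{-j}: v\in m_j\Z^d\}$. The completion is profinite.
\end{con}

\begin{con}[Archimedean norms]\label{arch}
Suppose $\Gamma$ is infinite and irreducible on $\Q^d$, and that the space $V\subset\R^d$ of vectors with bounded orbit is non-zero. The equivariant projection $\R^d\to V$ is injective on $\Z^d$, and $\dim V<d$. So an invariant Euclidean norm on $V$ pulls back to a norm on $\Z^d$ which is neither discrete nor precompact.
\end{con}

In \cite[Section 4]{PSS} it is asked whether every non-discrete norm on $\Z^2$ invariant under a thin Zariski dense subgroup $\Gamma<\SL_2(\Z)$ is precompact. It is also asked whether the sums of boundedly many elements of $\Gamma$ cover a congruence subgroup of $\SL_2(\Z)$. The authors treat groups generated by two opposite elementary matrices, and they point out that the second question is akin to the sum--product phenomena behind super-approximation.

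\paragraph{Definitions and a first observation.}
Throughout, $R=\Z[1/q_0]$ with $q_0\ge1$, and $\Gamma<\GL_d(R)$ is generated by a finite symmetric set $\Omega\ni1$. Its Zariski closure is denoted by $G$. For $q$ prime to $q_0$, let $\Gamma_q$ and $\Gamma(q)$ be the image and the kernel of reduction modulo $q$. Let $R[\Gamma]\subset M_d(R)$ be the $R$-span of $\Gamma$.

\begin{defin}
The group $\Gamma$ has \emph{super-approximation} if the Cayley graphs of all the groups $\Gamma_q$ with respect to $\Omega$ have a uniform spectral gap. It is an \emph{additive basis} if for some $M$ every element of $R[\Gamma]$ is a sum of at most $M$ elements of $\pm\Gamma$.
\end{defin}

The link with norms is the following observation, essentially made in \cite{PSS}.

\begin{prop}\label{easy}
If $\Gamma<\GL_d(\Z)$ is an additive basis and is irreducible on $\Q^d$, then every non-discrete $\Gamma$-invariant norm on $\Z^d$ has profinite completion.
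\end{prop}
\begin{proof}
For $v\ne0$ the subgroup $\Z[\Gamma]v$ has finite index, and it lies in the ball of radius $M\norm v$. So every ball around $0$ contains a subgroup of finite index.
\end{proof}

\paragraph{The main results -- expansion.}
Our principal result is the following.

\begin{thm}\label{super}
A finitely generated group $\Gamma<\GL_d(\Z[1/q_0])$ has super-approximation if and only if the identity component $G^\circ$ of its Zariski closure is perfect.
\end{thm}

Salehi Golsefidy and Varj\'u \cite{SGV} proved this for square-free moduli, which gives the necessity of the condition, and raised the problem for all moduli. Their theorem followed work of Bourgain--Gamburd \cite{BG}, Bourgain--Gamburd--Sarnak \cite{BGS} and Varj\'u \cite{Var}. Salehi Golsefidy \cite{SG} extended it to prime powers and to bounded powers of square-free integers, and we use the latter result. For arbitrary moduli the closest earlier results known to us are those of Bourgain--Varj\'u \cite{BV} for Zariski dense subgroups of $\SL_d(\Z)$, of He--de Saxc\'e \cite{HS1} for integer matrices with simple closure, and of Tang--Zhang \cite{TZ} for $\SL_2\times\SL_2$ and ${\rm ASL}_2$. Theorem \ref{super} allows any number of simple factors, any unipotent radical, and denominators.

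\paragraph{The main results -- sums and norms.}
The \emph{size} of a matrix or vector over $R$ is the largest absolute value of an entry at the places $\infty$ and $p\mid q_0$. We write $\Q_\infty=\R$.

\begin{thm}\label{waring}
Suppose $G^\circ$ is semisimple. Then $\Gamma$ is an additive basis if and only if, for $v=\infty$ and for every prime $v\mid q_0$, no non-zero vector of $\Q_v^d$ has a bounded orbit. In that case, for an element of size at most $T\ge2$, the summands can be chosen of word length $O(\log T)$.
\end{thm}

\begin{cor}\label{norms}
\begin{enumerate}[(i)]
\item Let $\Gamma<\GL_d(\Z)$ be infinite, finitely generated and irreducible on $\Q^d$, with $G^\circ$ semisimple. Either Construction \ref{arch} applies, or every $\Gamma$-invariant norm on $\Z^d$ is discrete or has profinite completion. The latter holds for every Zariski dense subgroup of $\SL_d(\Z)$, $d\ge2$.
\item Let $\Gamma<\SL_2(\Z)$ be Zariski dense. For some $M$, the set of sums of at most $M$ elements of $\Gamma$, without signs, contains a congruence subgroup of $\SL_2(\Z)$.
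\end{enumerate}
\end{cor}

Thus both questions of \cite{PSS} on thin groups have positive answers.

\paragraph{The idea of the proof.}
Let $X\subset\Gamma$ be a set which is not too rare for the random walk at times of order $n$. Theorem \ref{sp} says that a bounded number of additions and multiplications produce from $X$ a dilate of an entire box of scalars, of side $e^n$. Its proof is an arithmetic version of the argument of Edgar and Miller \cite{EM} on Borel subrings of $\R$, which was adapted to finite fields in \cite{BKT}. In an ultraproduct, a second moment estimate shows that the scalars obtained from $X$ generate a subfield of finite codegree. A projection onto this subfield is then regular enough for induction to apply to it, so it is the identity.

The deduction of Theorem \ref{super} follows the scheme of \cite{BG} and \cite{BV}. The modulus is split according to the size of its exponents, and the large exponents are treated through the adjoint action. We pass between the group and its Lie algebra as in \cite{HS1}. The additive input of \cite{BV} and \cite{HS1} is the quantitative equidistribution of random walks on tori \cite{BFLM,HS2}, and this is what Theorem \ref{sp} replaces.

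\paragraph{Plan of the paper.}
Section \ref{secsp} contains the sum--product theorem. Theorem \ref{super} is proved in Section \ref{secsuper}, and Theorem \ref{waring} and Corollary \ref{norms} in Section \ref{secnorm}. Section \ref{questions} lists some questions. Appendix \ref{app} contains the second moment estimate.

\section{Sums and products in thin groups}\label{secsp}

\subsection{Generalities}
The letters $c,C$ denote positive constants which may change from line to line. They depend only on $\Gamma$, $\Omega$, $q_0$ and the representation at hand. Sizes in a free $R$-module are taken in a fixed basis. We use three trivial facts, where $T\ge2$. A word of length $m\geq 1$ has size at most $e^{Cm}$. There are at most $T^C$ elements of size at most $T$. A submodule of full rank spanned by such elements has index at most $T^C$.

Write $G(\Z_p)=G(\Q_p)\cap\GL_d(\Z_p)$. We say that $\Gamma$ is in \emph{standard position} if $G$ is connected, perfect and simply connected, and the closure of $\Gamma$ in $\prod_{p\nmid q_0}G(\Z_p)$ is an open subgroup of the form $\prod U_p$. Then $U_p=G(\Z_p)$ for almost all $p$, and $\Gamma_q$ is the product of the groups $\Gamma_{p^e}$ over $p^e\,\|\,q$.

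\begin{lem}\label{position}
If $G^\circ$ is perfect, there is a finitely generated group of block diagonal matrices over $R$, in standard position, which is mapped by its first block onto a finite-index subgroup of $\Gamma$.
\end{lem}
\begin{proof}
Let $\tilde G\to G^\circ$ be the simply connected cover. The cokernel of $\tilde G(\Q)\to G^\circ(\Q)$ is abelian of finite exponent. So the preimage $\tilde\Gamma\subset \tilde G(\Q)$ of $\Gamma$ maps onto a subgroup of finite index, with finite kernel. It is finitely generated, Zariski dense, and bounded at every $p\nmid q_0$. Hence it preserves an $R$-lattice in a faithful representation of $\tilde G$, which we take as the second block. By strong approximation \cite[Theorem 5.4]{Nori}, the closure of a finitely generated Zariski dense subgroup of $\tilde G(R)$ in $\prod_{p\nmid q_0}\tilde G(\Z_p)$ is open. Now intersect $\tilde\Gamma$ with an open product subgroup of its closure.
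\end{proof}

Super-approximation clearly passes to the first block. It also passes from a finite-index subgroup $\Gamma'$, which we may take normal, to $\Gamma$. Indeed, an almost invariant vector in $\ell^2(\Gamma_q)$ is then close to a $\Gamma'$-invariant one, and on such vectors $\Gamma$ acts through the fixed finite group $\Gamma/\Gamma'$. \emph{Until the end of Section \ref{secsuper} we therefore assume that $\Gamma$ is in standard position}, and that $G\neq1$.

Let $\mu$ be the uniform measure on $\Omega$. We write $\mu^m$ for its convolution powers and for their images in the groups $\Gamma_q$.

\begin{thm}[\cite{SGV} for $L=1$, \cite{SG} in general]\label{sg}
For every $L$, the groups $\Gamma_q$ have a uniform spectral gap as $q$ runs over the divisors of $L$-th powers of square-free integers prime to $q_0$.
\end{thm}

Fix a $\Q$-representation $\rho$ of $G$ such that $\rho(\Gamma)$ has entries in $R$. Let $\Lambda$ and $B$ be the $R$-span and the $\Q$-span of $\rho(\Gamma)$.

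\begin{lem}\label{escape}
If $f:B\to\Q$ is affine and does not vanish identically on $\rho(\Gamma)$, then $\mu^m\{\gamma: f(\rho(\gamma))=0\}\le Ce^{-cm}$, with constants independent of $f$.
\end{lem}
\begin{proof}
Choose a basis $f_a$ for the functions $f\circ\rho$ on $G$, and $\gamma_b\in\Gamma$ with $\det(f_a(\gamma_b))\ne0$. We may assume that $f\circ\rho$ is a primitive integer combination of the $f_a$. For all primes $p\ge C$ its reduction is then a non-zero polynomial function of bounded degree on the geometrically irreducible variety $G$ over $\F_p$. By the Lang--Weil estimates it vanishes on a proportion at most $C/p$ of $G(\F_p)=\Gamma_p$. By Theorem \ref{sg}, $\mu^m\le2/|\Gamma_p|$ on $\Gamma_p$ for $p\le e^{cm}$. Take $p$ of this order.
\end{proof}

Let $k$ be a number field, with absolute values normalized by the product formula, and put $H(x)=\prod_v\max(1,|x|_v)$. A \emph{radius} is a family $\beta=(\beta_v)$ with $\beta_v\in|k_v^\times|_v$, almost all equal to $1$. Put $\norm\beta=\prod\beta_v$ and $\mathcal L(\beta)=\{x\in k:|x|_v\le\beta_v\text{ for all }v\}$. The following is classical; see \cite{Cas} and \cite[Chapter V]{Lang}.

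\begin{lem}\label{adele}
There is $C_k$ such that if $\norm\beta\ge C_k$, then $C_k^{-1}\norm\beta\le|\mathcal L(\beta)|\le C_k\norm\beta$, and for every adele $(a_v)$ there is $x\in k$ with $|x-a_v|_v\le\beta_v$ for all $v$.
\end{lem}

Let $S$ be the set of places of $k$ above $\infty$ or dividing $q_0$, let $\cO$ be the ring of $S$-integers, and put
$$\Bx(T)=\{x\in\cO: |x|_v\le T\text{ for all }v\in S\}.$$
The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{cover}
Given $k$, $q_0$, $m\geq 1$ and $\delta>0$, there is $r$ with the following property. Let $T\ge r$, and let $Z\subset\Bx(T)^m$ have at least $T^\delta$ elements. Let $E\subset k$ consist of $1$ and of all coordinates of elements of $Z-Z$. Then $\Bx(T)\subset b_1E+\dots+b_rE$ for some $b_j\in k$ with $H(b_j)\le T^r$.
\end{lem}

\subsection{The sum--product theorem}
Let $J$ be the radical of $B$, and use a bar for images in
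$$\bar B=B/J=B_0\times B_1\times\dots\times B_\ell .$$
Here $B_0$ is the simple factor $\Q$ on which $\Gamma$ acts trivially, or $0$ if there is no such factor. The other simple factors are $B_1,\dots,B_\ell$, and their product is $B_+$. Let $k_i\subset B_i\subset\bar B$ be the center of $B_i$, with its ring $\cO_i$ and its boxes $\Bx_i(T)$. Since $\Lambda$ is integral over $R$, its image in $B_i$ meets $k_i$ inside $\cO_i$.

For $X\subset\Gamma$, let $X[M,n]\subset\Lambda$ be the set of sums of at most $M$ terms $\pm\rho(\gamma_1\cdots\gamma_j)$, where $0\le j\le M$ and each $\gamma_a\in X$ has word length at most $Mn$.

\begin{thm}\label{sp}
There is $M_0$ with the following property. Let $n\ge M_0$, and let $X\subset\Gamma$ satisfy $\mu^{2m}(X)\ge e^{-n/M_0}$ for $1\le m\le M_0n$. Then:
\begin{enumerate}[(i)]
\item $X[M_0,n]$ spans $B$, and $X[M_0,n]\cap J$ spans $J$.
\item For each $i\ge1$ there is $D_i\in k_i^\times$ with $D_i\Bx_i(e^n)\subset\overline{X[M_0,n]}$.
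\end{enumerate}
\end{thm}

\begin{proof}
Suppose there is a counterexample for every value of $M_0$, and let $(n,X)$ be an ultraproduct of these counterexamples. We will prove (i) and (ii) for $(n,X)$ with some finite $M_0$, which contradicts \L o\'s's theorem.

A star denotes an ultrapower. An \emph{internal} set is an ultraproduct of sets, and a \emph{$\sigma$-internal} set is a countable union of internal sets. We use \emph{saturation}: if an internal set is covered by countably many internal sets, then it is covered by finitely many of them. Let $\Q^\flat\subset{}^*\Q$ be the field of elements of height at most $e^{tn}$ for some finite $t$. For a finite-dimensional $\Q$-space $V$ put $V^\flat=V\otimes\Q^\flat\subset{}^*V$. Then $k_i^\flat$ is the field of elements of ${}^*k_i$ of height $e^{O(n)}$, and $B_i^\flat$ is simple. Consider the $\sigma$-internal ring
$$\cR=\bigcup_{M\text{ finite}}X[M,n]\subset B^\flat .$$

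For each finite $t\ge1$ we have $\mu^{2tn}(X)\ge e^{-o(n)}$. Let $X_t$ be the set of elements of $X$ of word length at most $2tn$. Lemma \ref{escape} gives
\begin{equation}\label{rich}
\cR\text{ spans }B^\flat\text{ over }\Q^\flat,\qquad X_t\text{ has at least }e^{ctn}\text{ images in }B_i^\flat\quad(i\ge1).
\end{equation}

\emph{Step 1: an additive map $\varphi$ between finite-dimensional $\Q^\flat$-spaces whose graph is $\sigma$-internal is linear.}
It suffices to treat maps defined on $\Q^\flat$. Let $a,b\in\Q^\flat$ be positive nonstandard integers. By saturation the restriction of $\varphi$ to $\{j/b:0\le j\le a+b\}$ is internal. So internal induction gives $\varphi(j/b)=j\varphi(1/b)$ on this set. Taking $j=a$ and $j=b$ gives $\varphi(a/b)=(a/b)\varphi(1)$.

\emph{Step 2: one simple factor.}
Fix $i\ge1$ and let $\cR_i$ be the image of $\cR$ in $B_i^\flat$. It spans $B_i^\flat$, so it is a prime ring satisfying a polynomial identity, with center $A_i=\cR_i\cap k_i^\flat$. Let $F$ be the fraction field of $A_i$. By Posner's theorem \cite[Theorem 13.6.5]{MR}, $\cR_iF$ is a finite-dimensional central simple $F$-algebra. In particular, every non-zero ideal of $\cR_i$ contains a non-zero element of $A_i$.

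Let $x_1,\dots,x_m\in F$ denote the coordinates of $x\in\cR_iF$ in a fixed $F$-basis. Every linear endomorphism of a central simple algebra is a finite sum of maps $x\mapsto axb$. Clearing denominators, we find $0\ne u\in A_i$ such that each map $x\mapsto ux_j$ is such a sum with $a,b\in\cR_i$. So $x\mapsto(ux_1,\dots,ux_m)$ is an injection $\cR_i\to A_i^m$, given by an internal formula. By \eqref{rich}, it sends the image of $X_t$ to an internal set of at least $e^{ctn}$ points in $\Bx_i(e^{Ktn})^m$, where $K\geq 1$ is finite and independent of $t$. Lemma \ref{cover} now gives a finite $r$, \emph{independent of $t$}, such that
\begin{equation}\label{module}
\Bx_i(e^{Ktn})\subset b_1A_i+\dots+b_rA_i\quad\text{for some }b_1,\dots,b_r\in k_i^\flat .
\end{equation}

Any finite subset of $k_i^\flat$ has a non-zero multiple inside one of these boxes. Hence $[k_i^\flat:F]\le r$. Choose an $F$-basis of $k_i^\flat$ beginning with $1$, and let $\varphi:k_i^\flat\to F\subset k_i^\flat$ be the first coordinate. The field $F$ is $\sigma$-internal and the basis is finite, so the graph of $\varphi$ is $\sigma$-internal. By Step 1, $\varphi$ is the identity on $\Q^\flat$, so $\Q^\flat\subset F$. By \eqref{rich} we conclude that
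\begin{equation}\label{fractions}
\cR_iF=B_i^\flat,\qquad F=k_i^\flat .
\end{equation}
The $b_j$ in \eqref{module} therefore have a common denominator in $A_i$. So there is $0\ne a_i\in A_i$ with $a_i\Bx_i(e^n)\subset A_i$.

\emph{Step 3: separating the factors.}
Let $P_i$ be the kernel of $\cR\to B_i^\flat$. We claim that $P_j\not\subset P_i$ whenever $i\ge1$ and $j\ne i$. For $j=0$, use $\rho(\gamma)-1$, where $\gamma\in X_1$ is non-trivial in $B_i^\flat$. Let $j\ge1$ and suppose that $P_j\subset P_i$. We get a surjective ring homomorphism $\psi:\cR_j\to\cR_i$.

Suppose $\psi$ is injective. By \eqref{fractions} it extends to an isomorphism $B_j^\flat\to B_i^\flat$ with $\sigma$-internal graph. This graph is a proper subspace of $B_j^\flat\times B_i^\flat$ by Step 1, and it contains the image of $\cR$. This contradicts \eqref{rich}.

Otherwise $\psi(z)=0$ for some $0\ne z\in A_j$. Let $Y\subset\cR_j$ be an internal subset of the image of $X_t$, with at least $e^{ctn}$ elements, on which $\psi$ is injective. For finite $s$, the sums $y_0+zy_1+\dots+z^{s-1}y_{s-1}$ with $y_a\in Y$ are distinct: apply $\psi$ to recover $y_0$, cancel $z$, and repeat. These sums have size at most $e^{(Ct+K's)n}$, where $K'$ depends only on $z$. Counting gives $cst\le C(t+K's)$. This is false if we choose first $s$ and then $t$ large. The claim follows.

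Since $P_i$ is prime, it does not contain $\bigcap_{j\ne i}P_j$. The image of this intersection is a non-zero ideal of $\cR_i$. So there is $z_i\in\cR$ with $\bar z_i\in k_i^\flat\setminus\{0\}$. Put $D_i=\bar z_ia_i$. Then $D_i\Bx_i(e^n)\subset\bar\cR$, and saturation gives (ii).

\emph{Step 4: the radical.}
Let $J'$ be the $\Q^\flat$-span of $\cR\cap J^\flat$. It is an ideal of $B^\flat$ by \eqref{rich}. To finish (i) we must show that $B'=B^\flat/J'$ has the same dimension as $\bar B$.

If $u\in\cR$ and $\bar u$ is central, then $[u,\cR]\subset\cR\cap J^\flat$, so $u$ is central in $B'$. This applies to $z=\sum_{i\ge1}z_i$. Hence $B'=B'_0\times B'_+$, with $z$ nilpotent in the first factor and invertible in the second. The semisimple quotients of these factors are $B_0^\flat$ and $B_+^\flat$. The image of $G$ in $B_0'$ is unipotent, hence trivial since $G$ is perfect. It spans $B'_0$, so $B'_0=B_0^\flat$.

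By \eqref{fractions} and the existence of the $z_i$, every element of $B_+^\flat$ has the form $\bar x/\bar u$. Here $x,u\in\cR$, both $\bar x$ and $\bar u$ lie in $B_+^\flat$, and $\bar u$ is a central unit of $B_+^\flat$. Such a $u$ is a central unit in $B'_+$. Define $\sigma:B_+^\flat\to B'_+$ by $\sigma(\bar x/\bar u)=xu^{-1}$. This is well defined, because $\bar x/\bar u=\bar x'/\bar u'$ implies $xu'-x'u\in\cR\cap J^\flat$. The map $\sigma$ is additive and has $\sigma$-internal graph, so it is linear. Its image contains the image of every $x\in\cR$, namely as $\sigma(\overline{xz}/\bar z)$. By \eqref{rich} it is onto, and so $\dim B'_+\le\dim B_+$.
\end{proof}

\subsection{From boxes to residue classes}
The box in Theorem \ref{sp} can be enlarged without changing $D_i$, by expanding in a large base.

\begin{lem}\label{digits}
Let $w\in S$ and $t\in\Bx(T)$ with $|t|_w\ge16$. Let $y\in k$ satisfy $|y|_w\le|t|_w^s$, and $|y|_v\le1$ for all $v\ne w$. Then $y=\sum_{j=0}^{2s}t^jy_j$ with $y_j\in\Bx(CT)$.
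\end{lem}
\begin{proof}
By Lemma \ref{adele} there is $y'\in k$ with $|y'-y/t|_w\le C$, and $|y'|_v\le1$ for $v\ne w$. Then $y_0=y-ty'$ lies in $\Bx(CT)$, and
$$|y'|_w\le4\max(|y/t|_w,C)\le\max(|y|_w|t|_w^{-1/2},4C).$$
Repeat with $y'$. After $2s$ steps the quotient itself lies in $\Bx(4C)$.
\end{proof}

\begin{cor}\label{modq}
There is $C_0$ such that for every $0<\eps<1$ there is $M$ with the following property. Let $q\ge M$ be prime to $q_0$, let $n=\lceil\eps\log q\rceil$, and suppose that $\mu^{2m}(X)\ge e^{-n/M_0}$ for $1\le m\le C_0n$. Then for some positive integer $N\le q^{C_0\eps}$,
$$N(\bar\Lambda\cap B_+)\subset\overline{X[M,n]}+q\bar\Lambda .$$
\end{cor}
\begin{proof}
Fix $i\ge1$. Since $0\ne D_i\in\cO_i$, we have $|D_i|_w\ge1$ for some $w\in S$. So $D_i\Bx_i(e^n)$ contains an element $t$ with $|t|_w\ge e^{cn}$. As $t\in\overline{X[M_0,n]}$, it lies in $\Bx_i(e^{Cn})$. Choose $n'=O(n)$, $n'\ge n$, so that the digits in Lemma \ref{digits} lie in $\Bx_i(e^{n'})$. Apply Theorem \ref{sp} again with $n'$, obtaining $D_i'$.

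By Lemma \ref{adele}, every class of $\cO_i/q\cO_i$ contains some $y$ with $|y|_w\le q^C$, and $|y|_v\le1$ for $v\ne w$. It has $O(1/\eps)$ digits, so $D_i'y=\sum_jt^j(D_i'y_j)$ lies in $\overline{X[M_1,n]}$, with $M_1$ depending on $\eps$. Also $D_i'\cO_i\subset\bar\Lambda$, because a large box spans $\cO_i$ over $R$. Therefore $D_i'\cO_i\subset\overline{X[M_1,n]}+q\bar\Lambda$.

Let $h_a\in X[M_0,n]$ be a basis of $B$. The module $\sum_{i,a}D_i'\cO_i\bar h_a$ lies in $\overline{X[M,n]}+q\bar\Lambda$ for a suitable $M$. It has full rank in $\bar\Lambda\cap B_+$ and is spanned by elements of size at most $e^{Cn}$, with $C$ independent of $\eps$. Let $N$ be its index.
\end{proof}

\section{Super-approximation}\label{secsuper}

\subsection{Preparations}
Let $\g\subset M_d(\Q)$ be the Lie algebra of $G$, and put $\g_R=\g\cap M_d(R)$ and $\g_p=\g_R\otimes\Z_p$. Since $\g=[\g,\g]$, there is no non-zero $\Gamma$-invariant linear form on $\g$. For $j\ge2$ the exponential map is an isometry from $p^j\g_p$ onto $K_j=\{g\in G(\Z_p):g\equiv1\bmod p^j\}$. The following two lemmas are of a standard kind.

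\begin{lem}\label{quasi}
There are $p_0$ and $c_0>0$ with the following properties.
\begin{enumerate}[(i)]
\item For $p\ge p_0$ and all $e$, every non-trivial irreducible representation of $\Gamma_{p^e}$ has dimension at least $\sqrt p$. In particular $\Gamma_{p^e}$ is perfect.
\item An irreducible representation of $\Gamma_q$ which does not factor through $\Gamma_{q'}$ for any proper divisor $q'$ of $q$ has dimension at least $c_0q^{c_0}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $p$ be large. Since $G$ is simply connected, $G(\F_p)$ is generated by $p$-elements, and hence so is $\Gamma_{p^e}$. Each congruence layer is the module $\g_p/p\g_p$, which has no coinvariants. So an abelian quotient of $\Gamma_{p^e}$ is a $p$-group and factors through $\Gamma_p$. It is trivial, because a quotient $\Z/p\Z$ would contradict Theorem \ref{sg}. Thus $\Gamma_{p^e}$ is perfect. By Feit and Thompson \cite{FT}, a finite group with a faithful complex representation of degree less than $(p-1)/2$ has a normal Sylow $p$-subgroup. If such a group is perfect and generated by $p$-elements, it is trivial.

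(ii) By (i) and the product structure, it suffices to prove the bound $p^{e/2-C}$ for a representation $\pi$ of $U_p$ which is trivial on $K_e$ but not on $K_{e-1}$. Here $e$ may be assumed large. Put $f=\lceil e/2\rceil+1$. The exponential map identifies $K_f/K_e$ with the abelian group $p^f\g_p/p^e\g_p$. On it, $\pi$ contains a character $y\mapsto\exp(2\pi\sqrt{-1}\,\lambda(y)/p^e)$, with $\lambda:\g_p\to\Z_p$ linear and onto.

Since $[\g_R,\g_R]$ has finite index in $\g_R$, there are $x,y\in\g_p$ with $v_p(\lambda([x,y]))\le b$, where $b$ is independent of $p$. Fix $j\ge b+2$ such that $K_j\subset U_p$ for all $p$. On $p^j\Z_p$, the map $t\mapsto\lambda(\Ad(e^{tx})y)$ multiplies distances by exactly $|\lambda([x,y])|_p$, as its power series shows. So it takes at least $p^{e-f-j-b}$ values modulo $p^{e-f}$. Our character has at least this many conjugates, and all of them occur in $\pi$.
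\end{proof}

\begin{lem}\label{word}
Given $r$ and $L$, there are an integer $a\ge1$ and a group word $w$ such that, for every prime power $p^e$ and all $\xi_1,\dots,\xi_r\in p^{2\lceil e/L\rceil}M_d(\Z_p)$,
$$w(\exp\xi_1,\dots,\exp\xi_r)\equiv\exp\big(a(\xi_1+\dots+\xi_r)\big)\pmod{p^e}.$$
\end{lem}
\begin{proof}
Work in the free $\Q$-algebra on $x_1,\dots,x_r$, modulo the terms of degree at least $L$. The element $\exp(x_1+\dots+x_r)$ lies in the Mal'cev completion of the nilpotent group generated by the $\exp x_i$. So some power of it lies in that group, which gives $a$ and $w$. As formal series, the two sides then agree in degrees $j<L$, and their coefficients in degree $j$ lie in $\frac1{j!}\Z$. After substitution, a term of degree $j\ge L$ has valuation at least $j(2\lceil e/L\rceil-1)\ge e$.
\end{proof}

\subsection{Growth of sets charged by the random walk}

\begin{prop}\label{growth}
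For every $\eps>0$ there are $\delta>0$ and $M$ with the following property. Let $q\ge M$ be prime to $q_0$ and let $A\subset\Gamma_q$ be symmetric. Suppose that $\mu^{n_0}(xA)\ge q^{-\delta}$ for some $x\in\Gamma_q$ and some $n_0\ge M\log q$. Then $|A^M|\ge q^{-\eps}|\Gamma_q|$.
\end{prop}

\begin{proof}
We may assume that $1/\eps$ is a large integer, and it suffices to obtain the bound $q^{-C\eps}|\Gamma_q|$. The constants $C$ do not depend on $\eps$. The constants $M_1,M_2,\dots$ may depend on it, and $q$ is large in terms of $\eps$.

\emph{Step 1: splitting the modulus.}
Write $q=\prod p^{e_p}$. Among the intervals $(\eps^{-j},\eps^{-j-1}]$ with $1\le j\le1/\eps$, there is one, say $(L_0,L]$, such that the product of the $p^{e_p}$ with $L_0<e_p\le L$ is at most $q^\eps$. Note that $L_0/L=\eps$ and $1/L\le\eps^2$. Put
$$q_s=\prod_{p\ge p_0,\ e_p\le L_0}p^{e_p},\qquad q_l=\prod_{e_p>L}p^{e_p},\qquad Q=\prod_{e_p>L}p^{2\lceil e_p/L\rceil}.$$
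Then $q_sq_l\ge q^{1-2\eps}$, $Q\le q^{4/L}$ and $q_l\mid Q^L$. Let $\delta=\eps^{1+1/\eps}\le1/L$, and define the symmetric set
$$X=\{\gamma\in\Gamma(Q):\gamma\bmod q\in A^2\}\ni1 .$$
Let $m\le n_0$. Some left translate of $A$ has $\mu^m$-measure at least $q^{-\delta}$. Its preimage in $\Gamma$ meets some coset of $\Gamma(Q)$ in a set $Y$ with $\mu^m(Y)\ge q^{-\delta}Q^{-d^2}$. Since $Y^{-1}Y\subset X$,
\begin{equation}\label{mass}
\mu^{2m}(X)\ge q^{-C/L}\qquad(1\le m\le n_0).
\end{equation}

\emph{Step 2: large exponents.}
We show that for some $M_1$,
\begin{equation}\label{large}
|X^{M_1}\bmod q_l|\ge q^{-C\eps}|\Gamma_{q_l}| .
\end{equation}
Assume $q_l>1$. Take $\rho=\Ad$, acting on $\g_R$, and $n=\lceil\eps\log q\rceil$. For small $\eps$ we have $C/L\le\eps/M_0$. So by \eqref{mass}, Theorem \ref{sp} and Corollary \ref{modq} apply to $X$.

By Theorem \ref{sp}(i) there are elements $g_j\in X^{M_0}$, of word length at most $Cn$, such that the $\Ad g_j$ form a basis of $B$. A linear form on $\g$ fixed by all the $g_j$ spans a $G$-invariant subspace, so it is zero because $G$ is perfect. Therefore
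$$\mathfrak m=\sum_j(\Ad g_j-1)\g_R$$
has full rank, and its index in $\g_R$ is at most $q^{C\eps}$. Let $\hat\g=\prod_{p\mid q_l}\g_p$ and $\xi_j=\log g_j\in Q\hat\g$. The series $(e^{\ad\xi_j}-1)/\ad\xi_j$ preserves $\hat\g$, so
\begin{equation}\label{seed}
\mathfrak m\subset\sum_j\ad(\hat\g)\,\xi_j .
\end{equation}

Filter $\g$ by the subspaces $J^i\g$. The modules $W_i=(J^i\g\cap\g_R)/(J^{i+1}\g\cap\g_R)$ are free over $R$, and $\Lambda$ acts on them through $\bar\Lambda$. The Lie algebra $\ad\g$ lies in $B$ and vanishes in $B_0$. So a fixed multiple of $\ad\g_R$ lies in $\Lambda$ and maps into $\bar\Lambda\cap B_+$. By Corollary \ref{modq} and \eqref{seed} there is $M_2$ such that the image of
$$Y_0=\sum_jX[M_2,n]\,\xi_j\subset\hat\g$$
in $W_0/q_lW_0$ contains a subgroup of index at most $q^{C\eps}$.

By Theorem \ref{sp}(i), $J$ has a basis of elements $u_a\in X[M_0,n]$. Put $Y_{i+1}=\sum_au_aY_i$. Then $Y_i$ lies in the $i$-th term of the induced filtration of $\hat\g$. The map $(w_a)\mapsto\sum u_aw_a$ from $\bigoplus_aW_i$ to $W_{i+1}$ is onto over $\Q$ and has size at most $q^{C\eps}$. So its cokernel has order at most $q^{C\eps}$. By induction, the image of $Y_i$ in $W_i/q_lW_i$ contains a subgroup of index at most $q^{C\eps}$. There are at most $\dim\g$ steps, so $Y'=\sum_iY_i$ has at least $q^{-C\eps}q_l^{\dim\g}$ elements modulo $q_l$.

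Every element of $Y'$ is a sum of at most $M_3$ terms
$$\pm\Ad(h)\xi_j=\log(hg_j^{\pm1}h^{-1}),\qquad h\in X^{M_3}.$$
By Lemma \ref{word}, $\exp(aY')$ lies in $X^{M_1}$ modulo $q_l$, where $a$ and $M_1$ are bounded in terms of $\eps$. Since $\exp$ is an isometry, $X^{M_1}$ has at least $q^{-C\eps}q_l^{\dim\g}$ elements modulo $q_l$. For the same reason $|\Gamma_{q_l}|\le|\Gamma_Q|\,q_l^{\dim\g}$. This proves \eqref{large}.

\emph{Step 3: small exponents.}
Let $P$ be the set of primes dividing $q_s$. For $I\subset P$ put $H_I=\prod_{p\in I}\Gamma_{p^{e_p}}$ and $r_I=\prod_{p\in I}p$, so that $|H_I|\le r_I^{d^2L_0}$. If $M$ is large, Theorem \ref{sg} gives $\mu^{2n_0}\le2/|H_P|$ on $H_P=\Gamma_{q_s}$. By \eqref{mass}, the image of $X$ in $H_P$ has density at least $q^{-C/L}$.

For $h\in H_I$, let $\alpha(I,h)$ be the density in $H_{P\setminus I}$ of the fiber of this image over $h$. Choose $(I,h)$ maximizing $\alpha(I,h)r_I^{-1/4}$. Comparison with $I=\emptyset$ gives $r_I\le q^{C/L}$, and hence
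\begin{equation}\label{lost}
|H_I|\le q^{CL_0/L}=q^{C\eps}.
\end{equation}
Let $\nu$ be the uniform measure on the chosen fiber, a subset of $H=H_{P\setminus I}$. By maximality, for $I'\subset P\setminus I$ the marginal of $\nu$ on $H_{I'}$ is bounded by $r_{I'}^{1/4}/|H_{I'}|$.

Let $\pi$ be an irreducible representation of $H$ which is non-trivial exactly on the factors in $I'$. Parseval's identity on $H_{I'}$ gives $\dim\pi\cdot\norm{\pi(\nu)}^2\le r_{I'}^{1/4}$. By Lemma \ref{quasi}(i), $\norm{\pi(\nu)}\le r_{I'}^{-1/8}$. With $s=8(d^2L_0+2)$, Fourier inversion gives, for every $y\in H$,
$$\big||H|\,\nu^{*s}(y)-1\big|\le\sum_{I'\ne\emptyset}|H_{I'}|\,r_{I'}^{-s/8}\le\sum_{r\ge2}r^{-2}<1 .$$
So $X^s$ maps onto $H$.

\emph{Step 4: gluing.}
The group $H$ is perfect and has $|\Omega|$ generators. Nikolov and Segal \cite{NS} bound the commutator width of a finite group in terms of its number of generators. So every element of $H$ is a product of $f=f(|\Omega|)$ commutators. Consequently, if a symmetric set $Y\subset\Gamma(Q')$ maps onto $H$, then so does $Y^{4f}\cap\Gamma(Q'^2)$. Start from $X^s\subset\Gamma(Q)$ and apply this $\lceil\log_2L\rceil$ times. We find that $X^{M_4}\cap\Gamma(q_l)$ maps onto $H$. By \eqref{large} and \eqref{lost},
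$$|A^{2M_1+2M_4}|\ge|X^{M_1}\bmod q_l|\cdot|H|\ge q^{-C\eps}|\Gamma_{q_l}||\Gamma_{q_s}|\ge q^{-C\eps}|\Gamma_q| .\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{super}}
Necessity is in \cite{SGV}. For sufficiency we use the flattening argument of \cite{BG} and the multiplicity argument of Sarnak and Xue \cite{SX}.

The weighted Balog--Szemer\'edi--Gowers lemma \cite[Lemma 1.4.1]{Tao} gives an absolute constant $C_1$ with the following property. Let $\nu$ be a symmetric probability measure on a finite group, let $K\ge2$, and suppose that $\norm{\nu*\nu}_2\ge K^{-1}\norm\nu_2$. Then there is a symmetric set $A$ such that $|A^j|\le K^{C_1j}\norm\nu_2^{-2}$ for all $j\ge1$, and $\nu(xA)\ge K^{-C_1}$ for some $x$.

Let $\eps=c_0/4$, and take $\delta$ and $M$ from Proposition \ref{growth}. Choose $\eta>0$ with $C_1\eta\le\delta$ and $C_1M\eta\le\eps$. Let $q$ be large and put $K=q^\eta$. Start with $n=\lceil M\log q\rceil$ and double $n$ repeatedly. The $\ell^2$-norm of $\mu^n$ on $\Gamma_q$ can drop by a factor $K$ at most $d^2/\eta$ times. So the lemma applies to $\nu=\mu^n$ for some $n$ with $M\log q\le n\le C\log q$. Proposition \ref{growth} then gives
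$$q^{-\eps}|\Gamma_q|\le|A^M|\le q^\eps\norm{\mu^n}_2^{-2}.$$

Let $\lambda$ be an eigenvalue of $\mu$ in a non-trivial irreducible representation $\pi$ of some $\Gamma_q$, with $q$ minimal. If $q$ is large, Lemma \ref{quasi}(ii) and Parseval's identity give
$$c_0q^{c_0}\lambda^{2n}\le\dim\pi\cdot\lambda^{2n}\le|\Gamma_q|\,\norm{\mu^n}_2^2\le q^{c_0/2}.$$
As $n\le C\log q$, we get $\lambda\le1-c$. The remaining $q$ are finite in number, and for them $\lambda<1$. \qed

\section{Norm rigidity for thin groups}\label{secnorm}

\subsection{Proof of Theorem \ref{waring}}
Suppose $\Gamma$ is an additive basis and $u\in\Q_v^d$ has a bounded orbit. Then $Ru$ is bounded, so $u=0$.

For the converse, note that the hypothesis passes to a finite-index subgroup $\Gamma'$. The conclusion passes back, since $R[\Gamma]$ is a finite sum of translates of $R[\Gamma']$. By Lemma \ref{position} we may thus take $\Gamma$ in standard position and prove the statement for its first block $\rho(\Gamma)$. Now $J=0$, because $G$ is semisimple, and $B_0=0$, because there are no fixed vectors.

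Let $x\in\Lambda$ have size at most $e^n$, with $n$ large. Call an element of $\Lambda$ \emph{cheap} if it lies in $\Gamma[M,n]$, with $M$ independent of $x$ and $n$. We must show that $x$ is cheap.

\emph{Step 1: there is $N\le e^{Cn}$, prime to $q_0$, such that for every fixed $K$ and every $y\in\Lambda$ of size at most $e^{Kn}$, the element $Ny$ is cheap.}

Fix $i$ and a place $w\in S$ of $k_i$. By hypothesis $\Gamma$ is unbounded in the completion of $B_i$ at $w$. The reduced trace form is non-degenerate, so the traces of $\Gamma$ are unbounded at $w$. Hence some $\gamma\in\Gamma$ has an eigenvalue of absolute value greater than $1$ there, and the largest $k_i$-coordinate of $\gamma^m$ in $B_i$ grows exponentially at $w$. Each coordinate map $B\to k_i\subset B$ is a sum of maps $z\mapsto azb$. So a positive integer multiple of it is a finite sum of maps $z\mapsto\pm\rho(\gamma')z\rho(\gamma'')$. We obtain a cheap $t_w\in k_i$ with $|t_w|_w\ge e^n$.

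Apply Theorem \ref{sp} to $X=\Gamma$ and a large multiple $n'$ of $n$, so that $D_i\Bx_i(e^{n'})$ consists of cheap elements. Let $z\in\Bx_i(e^{K'n})$ with $K'$ fixed. By Lemma \ref{adele}, choose $z_w\in k_i$ with $|z_w-z|_w\le C$, and $|z_w|_v\le1$ for $v\ne w$. Then $z-\sum_wz_w\in\Bx_i(C)$. Expanding each $z_w$ in the base $t_w$ by Lemma \ref{digits}, we see that $D_iz$ is cheap.

Let $N_1=\prod_i[\cO_i:D_i\cO_i]\le e^{Cn}$. By the product formula, $N_1/D_i\in\Bx_i(e^{Cn})$. Summing over $i$, we find that $N_1z$ is cheap for every scalar $z\in R$ of size $e^{O(n)}$. Fix $\gamma_1,\dots,\gamma_r\in\Gamma$ whose images form a basis of $B$. Then $N=N_1[\Lambda:\sum_jR\rho(\gamma_j)]$ has the required property.

\emph{Step 2: $x$ is congruent modulo $N\Lambda$ to a cheap element.}

Define $\Phi:G^r\to B$ by $\Phi(g_1,\dots,g_r)=\sum_j\rho(\gamma_jg_j)$. The image of its differential at the identity is $B\,d\rho(\g)$. This is a two-sided ideal which is non-zero in each simple factor, so it equals $B$.

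Put $\Lambda_p=\Lambda\otimes\Z_p$ and $E_p=\Phi(U_p^r)-\Phi(U_p^r)$. By the implicit function theorem $E_p$ contains an open subgroup of $\Lambda_p$. By Hensel's lemma it contains $p\Lambda_p$ for large $p$. Since $\Phi$ is dominant, the Lang--Weil estimates show that $E_p$ has density at least $c$ in $\Lambda_p/p\Lambda_p$ for large $p$. The $\lceil3/c\rceil$-fold sumset of a symmetric set of density at least $c$ containing $0$ is a subgroup. Here its index is at most $1/c<p$, so it is the whole group.

The closure of $\Gamma$ is $\prod U_p$, so these choices can be made independently at all primes. Thus signed sums of boundedly many elements of the closure of $\rho(\Gamma)$ cover an open subgroup of $\prod\Lambda_p$. Its finitely many cosets have representatives in $\Z[\rho(\Gamma)]$. Hence $x\equiv\sum_{j\le C}\pm\rho(g_j)\pmod{N\Lambda}$ for some $g_j\in\Gamma$.

This congruence depends only on the $g_j$ modulo a fixed multiple of $N$ which is prime to $q_0$. Expanders have logarithmic diameter, so by Theorem \ref{super} we may take the $g_j$ of word length $O(n)$. This proves Step 2.

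Finally $x-\sum\pm\rho(g_j)=Ny$, where $y\in\Lambda$ has size $e^{O(n)}$. So $x$ is cheap by Step 1. \qed

\subsection{Proof of Corollary \ref{norms}}
The first assertion of (i) follows from Theorem \ref{waring} and Proposition \ref{easy}. A Zariski dense subgroup of $\SL_d(\Z)$ contains a finitely generated one, which has no non-zero bounded orbit in $\R^d$. This gives the second assertion. It also allows us to assume in (ii) that $\Gamma$ is finitely generated.

In (ii) the ring $\Z[\Gamma]$ has finite index in $M_2(\Z)$, so it contains a congruence subgroup of $\SL_2(\Z)$. By Theorem \ref{waring}, it remains to write $-1$ as a sum of elements of $\Gamma$.

We claim that the convex cone generated by $\Gamma$ is $M_2(\R)$. Otherwise some non-zero linear form $f$ is non-negative on $\Gamma$. The normalized even powers of a hyperbolic element converge to a projection $P$ of rank one, say onto $\R u$. Then $f(gPh)\ge0$ for all $g,h\in\Gamma$. Since $\Gamma$ spans $M_2(\R)$, we can fix $h$ so that $g\mapsto f(gPh)$ is a non-zero linear function of $gu$. So $\Gamma u$ generates a proper invariant closed convex cone in $\R^2$. Its boundary determines one or two lines permuted by $\Gamma$, contrary to Zariski density.

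By Carath\'eodory's theorem, $-1$ is a non-negative combination of linearly independent elements of $\Gamma$. The coefficients are then rational. So $-m$ is a sum of elements of $\Gamma$ for some integer $m\ge1$, and we add $m-1$ copies of the identity. \qed

\section{Questions}\label{questions}

\paragraph{1. Sums without signs.}
The signs in Theorem \ref{waring} cannot be dropped when $\Gamma$ preserves a proper convex cone. The analogue of Hilbert's theorem itself is then the following question. \emph{Let $f$ be an integer polynomial which is positive and unbounded on an orbit of a thin subgroup of $\GL_d(\Z)$ with semisimple closure. Is every large multiple of the greatest common divisor of its values a sum of boundedly many values?} Our method subtracts from the start and does not answer this.

\paragraph{2. Effective bounds and positive characteristic.}
The constant $M_0$ comes from a compactness argument, so we obtain no explicit spectral gap and no explicit number of summands. \emph{How many summands are needed for a thin subgroup of $\SL_2(\Z)$, in terms of its critical exponent?} One may also ask for Theorem \ref{super} over global function fields, where the exponential map is not available.

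\paragraph{3. Cocompact lattices.}
It is conjectured in \cite{PSS} that every conjugation-invariant norm on a higher-rank arithmetic lattice is discrete or precompact; see \cite{Trost} and \cite{AM} for related progress. Our arguments need an abelian group on which the thin group acts, and they say nothing about the cocompact case of that conjecture.

\appendix
\section{Covering a box by dilates}\label{app}
We prove Lemma \ref{cover}. Here constants may depend on $k,q_0,m,\delta$, and $T$ is large. For a non-zero vector $y$ over $k$, let $|y|_v$ be the largest absolute value of a coordinate. Put $h(y)=\prod_v|y|_v\ge1$. Let $\sigma=\delta/(2|S|)$ and $s=\lceil4/\sigma\rceil$.

\emph{Step 1: a well spread subset.}
For $Z'\subset Z$ with at least two points, the diameters $\max_{z,z'\in Z'}|z-z'|_v$ form a radius $\alpha(Z')$, and $\norm{\alpha(Z')}\ge1$. Choose $Z_0$ maximizing $|Z'|/\norm{\alpha(Z')}^\sigma$, and put $\alpha=\alpha(Z_0)$. We have $\alpha_v\le4T$ on $S$ and $\alpha_v\le1$ elsewhere. Comparison with $Z$ gives $|Z_0|\ge cT^{\delta/2}\norm\alpha^\sigma$. By this and maximality, for every radius $\alpha'$ with $\norm{\alpha'}\ge1$ and every $a\in k^m$,
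\begin{equation}\label{frostman}
|Z_0\cap(a+\mathcal L(\alpha')^m)|\le C|Z_0|\big(\norm{\alpha'}/\norm\alpha\big)^\sigma .
\end{equation}

Let $z,z'$ be independent and uniform in $Z_0^s\subset k^{ms}$, and put $y=z-z'$. Consider the radii $\alpha'\le\alpha$ for which $\alpha'_v/\alpha_v$ is a power of $2$ at each archimedean place. If $y\ne0$, the least such radius with $y\in\mathcal L(\alpha')^{ms}$ satisfies $h(y)\le\norm{\alpha'}\le Ch(y)$. By \eqref{frostman}, a given $\alpha'$ arises in this way with probability at most $C(\norm{\alpha'}/\norm\alpha)^4$. Therefore
\begin{equation}\label{energy}
\mathbb E\Big[\frac{1_{y\ne0}}{h(y)}\Big]\le\frac C{\norm\alpha}\sum_{\alpha'}\Big(\frac{\norm{\alpha'}}{\norm\alpha}\Big)^3\le\frac C{\norm\alpha},
\end{equation}
since the sum is at most $\zeta_k(3)$ times a product of geometric series.

\emph{Step 2: random coefficients.}
Choose a radius $\theta$ with $T^3\le\theta_v\le CT^3$ on $S$, and $\theta_v=1$ elsewhere. Put $\beta_v=\theta_v/\alpha_v\ge1$. Let $b$ be uniform in $\mathcal L(\beta)^{ms}$. Its coordinates have height at most $\norm\beta\le T^C$. We claim that for every non-zero $y\in\mathcal L(\alpha)^{ms}$,
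\begin{equation}\label{hyper}
\mathbb P(b\cdot y=0)\le\frac C{\norm\beta\,h(y)} .
\end{equation}

Let $\kappa_v$ be a small constant at the archimedean places and $1$ elsewhere. Let $u\in k$ satisfy $|u|_v\le\kappa_v\beta_v|y|_v$ for all $v$. By Lemma \ref{adele} there are at least $c\norm\beta h(y)$ such $u$. We show that each of them equals $b\cdot y$ for some $b\in\mathcal L(\beta)^{ms}$.

Using a largest coordinate of $y$ at each place, we find an adelic vector $\tilde b$ with $\tilde b\cdot y=u$ and $|\tilde b|_v\le\kappa_v\beta_v$. Say $y_1\ne0$. In the standard basis $e_j$ we can write
$$\tilde b=\frac u{y_1}e_1+\sum_{j\ge2}t_j(y_1e_j-y_je_1)$$
with adeles $t_j$. Since $\norm\beta/h(y)\ge\norm\theta/\norm\alpha^2\ge cT$, Lemma \ref{adele} gives $t_j'\in k$ with $|t_j-t_j'|_v\le\kappa_v\beta_v/|y|_v$ for all $v$. Replacing $t_j$ by $t_j'$ produces the required $b$.

Choose one such $b$ for each $u$. The translates of $\{b'\in\mathcal L(\beta)^{ms}:b'\cdot y=0\}$ by these vectors are disjoint. They lie in $(\mathcal L(\beta)+\mathcal L(\beta))^{ms}$, which has at most $C|\mathcal L(\beta)|^{ms}$ elements. This proves \eqref{hyper}.

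\emph{Step 3: covering.}
By \eqref{energy}, \eqref{hyper} and the choice of $s$,
$$\mathbb P(b\cdot z=b\cdot z')\le|Z_0|^{-s}+\frac C{\norm\alpha\norm\beta}\le\frac C{\norm\theta}.$$
By the Cauchy--Schwarz inequality there is $b$ for which $W=\{b\cdot z:z\in Z_0^s\}$ has at least $c\norm\theta$ elements. On the other hand $|W+\Bx(T)|\le C\norm\theta$, by Lemma \ref{adele}.

Let $F\subset\Bx(T)$ be maximal such that the sets $f+W$, $f\in F$, are disjoint. Then $|F|\le C$ and $\Bx(T)\subset F+W-W$; this is Ruzsa's covering argument. Since $0,1\in E$, the coordinates of $b$ together with the elements of $F$ are the required $b_1,\dots,b_r$. \qed

\end{document}
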